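\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title[Polynomial decay on right-angled polygons]{Polynomial decay rate for the wave equation on almost every right-angled polygon with arbitrary damping}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the damped wave equation on a polygon with horizontal and vertical sides, such as an L-shaped domain, stretched horizontally by a factor $\tau$. For all $\tau$ outside a set of Hausdorff dimension zero we prove that \emph{every} non-zero bounded damping makes the energy of classical solutions decay at a polynomial rate. For almost every $\tau$, and every damping which is bounded below on some open set, the square root of the energy is $O(t^{-\alpha})$ for all $\alpha<1/16$. The same holds on translation surfaces. To our knowledge, polynomial decay for arbitrarily placed damping was previously known only for polygons which unfold to a torus.
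\end{abstract}

\maketitle

\section{Introduction}

\subsection{The main result}
A \emph{right-angled polygon} is a bounded connected open set $\Omega\subset\R^2$ whose boundary consists of finitely many disjoint simple closed curves, each made of finitely many horizontal and vertical segments. Examples are L-shaped domains and rectangles with rectangular holes. For $\tau>0$ put $\Omega_\tau=\{(\tau x,y);\,(x,y)\in\Omega\}$. A \emph{damping} is a function $a\in L^\infty(\Omega_\tau)$ with $a\geq0$ which does not vanish almost everywhere. The equation under study is
\begin{equation*}
\begin{cases}
u_{tt}-\Delta u+2au_t=0 & \text{in }(0,\infty)\times\Omega_\tau,\\
u=0 & \text{on }(0,\infty)\times\partial\Omega_\tau,\\
(u,u_t)|_{t=0}=U_0 .
\end{cases}
\end{equation*}
Classical data are those in $D=D(\Delta)\times H^1_0$, where $D(\Delta)=\{u\in H^1_0;\,\Delta u\in L^2\}$ carries the graph norm. We measure their decay by
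\begin{equation*}
\E(t)=\sup_{\norm{U_0}_D=1}E(t,U_0)^{1/2},\qquad E(t,U_0)=\frac12\int_{\Omega_\tau}\abs{\nabla u(t)}^2+\abs{u_t(t)}^2 .
\end{equation*}

\begin{Theorem}\label{thm:goal}
For every right-angled polygon $\Omega$ there are a set $Z_0\subset(0,\infty)$ of Hausdorff dimension zero and a set $Z_1\subset(0,\infty)$ of measure zero with the following properties.
\begin{enumerate}
\item[(a)] Let $\tau\notin Z_0$. For every damping on $\Omega_\tau$ there is $\alpha>0$ such that $\E(t)\lesssim t^{-\alpha}$.
\item[(b)] Let $\tau\notin Z_1$. If the damping is bounded below by a positive constant on some non-empty open set, then $\E(t)\lesssim t^{-\alpha}$ for every $\alpha<1/16$.
\end{enumerate}
\end{Theorem}

The exceptional sets do not depend on the damping. Notation is collected in Section \ref{sec:notation}. Section \ref{sec:proof} proves a stationary estimate, Theorem \ref{thm:main} below, and Section \ref{sec:decay} derives Theorem \ref{thm:goal} from it.

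\begin{Remark}\label{rem:variants}
Theorem \ref{thm:goal} also holds for the Neumann boundary condition, and with $\Omega$ replaced by any compact translation surface. Both variants are proved in Section \ref{sec:decay}.
\end{Remark}

\subsection{The semigroup approach}
The pair $(u,u_t)$ evolves under a $C_0$-semigroup whose generator has domain $D$. Its decay is governed by the operators
\begin{equation*}
P(s)=-\Delta-s^2+2isa:\ D(\Delta)\to L^2 .
\end{equation*}
We use the following consequence of the Borichev--Tomilov theorem \cite{BT}. It is contained in \cite[Proposition 2.4]{AL} and holds with any non-negative self-adjoint operator with compact resolvent in place of $-\Delta$.

\begin{Proposition}[Anantharaman--L\'eautaud]\label{prop:AL}
Assume that $a\phi\neq0$ for every eigenfunction $\phi$ of $-\Delta$. Then $P(s)$ is invertible for real $s\neq0$. If $\alpha>0$ and $\norm{P(s)^{-1}}_{L^2\to L^2}\lesssim s^{1/\alpha-1}$ as $s\to+\infty$, then $\E(t)\lesssim t^{-\alpha}$.
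\end{Proposition}

\subsection{Classification of the main result}
On the square, every damping gives $\E(t)\lesssim t^{-1/2}$. This follows from \cite{AL} and the observability of the Schr\"odinger equation on the torus from open sets \cite{Jaffard} and from measurable sets \cite{BZ}. If a periodic trajectory misses the support of $a$, no exponent $\alpha>1$ is possible \cite{AL}. The quasimodes which show this live near the trajectory and exist in any polygon, so a polynomial rate is the best one can expect in Theorem \ref{thm:goal}. Between these bounds the exponent depends on the fine structure of the damping. Stahn \cite{Stahn} proved that it equals $2/3$ for a constant damping on a strip. For later results on the torus see \cite{DK,Sun,Deng}.

Once the polygon has a reflex vertex, the known results restrict the location of the damping. In partially rectangular domains it has to be positive on the closure of the non-rectangular part \cite{BH,AL}. In a general polygon, eigenfunctions are controlled from a neighbourhood of the vertices by a theorem of Hassell, Hillairet and Marzuola \cite{HHM}; see \cite{CGM,QD} for polyhedra and for the Schr\"odinger equation. In a rational polygon, a sequence of eigenfunctions of density one equidistributes \cite{MR}, but the decay rate is determined by the worst sequence. For a damping in an arbitrary small disc of an L-shaped domain we know of no earlier rate better than logarithmic, which is the type of bound that holds without any geometric hypothesis \cite{Lebeau}.

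The proof for the square is not expected to carry over. Bogomolny and Schmit \cite{BS} argued that repeated diffraction at vertices acts as an almost perfect mirror and confines waves to bands of periodic trajectories. This speaks against Schr\"odinger observability from small sets. Our proof uses diffraction in the opposite way: a wave which is singular at a vertex radiates in almost every direction, and so it cannot hide from the damping.

Several ingredients have predecessors. The relation between incoming and outgoing waves at a cone point goes back to Sommerfeld and to Cheeger and Taylor \cite{CT}, and the way we use it is in the spirit of \cite{BPS}. Differentiating invisible solutions to produce new ones is an idea of Bardos, Lebeau and Rauch \cite{BLR}. The role of cone points in the commutation of $\partial_x$ and $\partial_y$ appears in Forni's work \cite{Forni}. Eigenfunctions were continued holomorphically along geodesics by Zelditch \cite{Zelditch}. Varying a length to obtain spectral information for almost every billiard is Hassell's method \cite{Hassell}; see also \cite{LZ}.

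Three questions remain open. We do not claim that $1/16$ is optimal. We do not treat polygons with other angles. Finally, we do not know whether exceptional values of $\tau$ really occur; our argument excludes $\tau=1$ whenever $\Omega$ is tiled by unit squares.

\subsection{From waves to stationary waves}
Four mirror images of a right-angled polygon can be glued to a translation surface, so we work on such surfaces. If $X$ is one, $X_\tau$ denotes the surface obtained by applying $(x,y)\mapsto(\tau x,y)$ in all charts.

\begin{Theorem}\label{thm:main}
For every translation surface $X$ there are a set $Z_0\subset(0,\infty)$ of Hausdorff dimension zero and a set $Z_1\subset(0,\infty)$ of measure zero with the following properties.
\begin{enumerate}
\item[(a)] Let $\tau\notin Z_0$ and let $\omega\subset X_\tau$ have positive measure. Then there are $M,s_0>0$ such that
\begin{equation}\label{eq:main}
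\norm{u}_{L^2(X_\tau)}\leq s^M\left(\norm{(\Delta+s^2)u}_{L^2(X_\tau)}+s\norm{u}_{L^2(\omega)}\right)
\end{equation}
for all $s\geq s_0$ and all $u\in D(\Delta)$.
\item[(b)] If $\tau\notin Z_1$ and $\omega$ is open and non-empty, then every $M>7$ is admissible.
\end{enumerate}
\end{Theorem}

In the situation of (b), \emph{all} normalized eigenfunctions $\phi$ with large eigenvalue $\lambda$ therefore satisfy $\norm{\phi}_{L^2(\omega)}\geq\lambda^{-4-\eps}$, for any fixed $\eps>0$.

\section{Notations and conventions}\label{sec:notation}

\emph{Constants.} We write $\varphi\lesssim\psi$ if $\varphi\leq C\psi$ for all large $s$ (or $t$). The constants $C$ and $c$ may change from line to line. They may depend on the surface, on $\omega$ and on other fixed parameters, but not on $s$ or $u$. We write $\norm{\cdot}$ for the $L^2$-norm on the whole space and $\norm{\cdot}_\omega$ for that on $\omega$.

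\emph{Translation surfaces.} A translation surface $X$ is a compact connected surface glued from finitely many Euclidean polygons by translations. It is flat outside a finite set $\Sigma$ of cone points, whose angles are multiples of $2\pi$. The vector fields $\partial_1=\partial_x$ and $\partial_2=\partial_y$ are defined on $X\setminus\Sigma$. The space $H^1(X)$ consists of the $L^2$-functions whose gradient on $X\setminus\Sigma$ is square integrable. Points have zero capacity, so $C_c^\infty(X\setminus\Sigma)$ is dense in $H^1(X)$. Hence $\partial_1$ and $\partial_2$ are skew-symmetric on $H^1(X)$, and the self-adjoint operator $-\Delta$ of the Dirichlet form has the domain
\begin{equation*}
D(\Delta)=\{u\in H^1(X);\ \Delta u\in L^2(X\setminus\Sigma)\}.
\end{equation*}
By Dirichlet--Neumann bracketing its eigenvalues $0=\lambda_1<\lambda_2\leq\dots$ satisfy $ck\leq1+\lambda_k\leq Ck$.

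\emph{Polar coordinates.} Fix $r_0>0$ such that the balls of radius $2r_0$ around the cone points are disjoint and conical. Near a point $p$ of angle $2\pi N$ (regular points have $N=1$) we use polar coordinates $(r,\theta)$ with $\theta\in\R/2\pi N\Z$, and we write $u=\sum_{\nu\in\Z/N}u_\nu(r)e^{i\nu\theta}$. An eigenfunction $\phi$ with eigenvalue $\sigma^2>0$ has the expansion
\begin{equation}\label{eq:expansion}
\phi=\sum_{\nu\in\Z/N}c_\nu(\phi)J_{\abs{\nu}}(\sigma r)e^{i\nu\theta}.
\end{equation}
The unit speed geodesic which leaves $p$ in the direction $\theta$ is the \emph{ray} $\gamma_\theta$. It stops when it hits $\Sigma$, which happens only for countably many $\theta$.

\emph{Bessel functions.} We use the following facts from \cite[\S\S10.9, 10.14, 10.17, 10.19]{DLMF}. For $m\geq0$ and $\abs{\arg w}\leq\pi$,
\begin{equation}\label{eq:B1}
\abs{J_m(w)}\leq2e^{\abs{\Im w}},\qquad\abs{J_m(w)}\leq\frac{\abs{w/2}^m}{\Gamma(m+1)}e^{\abs{\Im w}} .
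\end{equation}
(The first bound follows from Schl\"afli's integral.) For $m\geq1/N$ and $0<x\leq1$,
\begin{equation}\label{eq:B2}
J_m(mx)\geq x^mJ_m(m)\geq c\,x^mm^{-1/3}.
\end{equation}
For $w\geq1+m^2$ the Hankel functions $H^\pm_m=J_m\pm iY_m$ satisfy
\begin{equation}\label{eq:B3}
H^\pm_m(w)=w^{-\frac12}e^{\pm i(w-\frac{\pi m}2)}\bigg(\sum_{l<L}\frac{p^\pm_l(m^2)}{w^l}+O_L\Big(\frac{(1+m^2)^L}{w^L}\Big)\bigg),
\end{equation}
where $p_l^\pm$ is a polynomial of degree $l$. This expansion may be differentiated in $w$.

\emph{Two-constants theorem.} If $F$ is holomorphic in a domain, $\abs{F}\leq L$, and $\abs{F}\leq\eps L$ with $\eps\leq1$ on a boundary set of harmonic measure at least $\vartheta$ at $w$, then $\abs{F(w)}\leq\eps^\vartheta L$. We record one special case. Let $F(\theta)=\sum_{\nu>0}F_\nu e^{i\nu\theta}$, with $\nu\in\Z/N$, converge absolutely. Assume that $\abs{F}\leq L$, and that $\abs{F}\leq\eps L$ outside a set of relative measure $q<1$. Then
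\begin{equation}\label{eq:twoconst}
\abs{F_\nu}\leq2^N\eps^\vartheta L\quad\text{for }0<\nu<1,\qquad\text{where }\vartheta=\max\Big(1-3q,\frac{1-q}3\Big).
\end{equation}
Indeed, $F$ is a power series in $w=e^{i\theta/N}$. For $\abs{w}=1/2$ the Poisson kernel lies between $1/3$ and $3$, and Cauchy's estimate on this circle gives \eqref{eq:twoconst}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The proof has four steps. First we show that for most $\tau$, eigenfunctions with very close eigenvalues have almost the same horizontal kinetic energy. This is the only place where $\tau$ matters. Next we consider a quasimode $u$ which is very small on $\omega$, and show that its singularities at the cone points are very small. It follows that $\partial_xu$ and $\partial_yu$ are quasimodes with the same frequency. Together with the first step, this forces $u$ to be an approximate solution of ordinary differential equations along horizontal and vertical lines. These carry the smallness from $\omega$ to the whole surface.

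\subsection{Stretching the surface}
For $\beta>0$ and $s\geq1$ let $V_s$ be the span of the eigenfunctions whose eigenvalues satisfy $\abs{\lambda-s^2}\leq s^{-\beta}$. Put
\begin{equation*}
\osc(s)=\sup\big\{\norm{\partial_xv}^2-\norm{\partial_xv'}^2;\ v,v'\in V_s,\ \norm{v}=\norm{v'}=1\big\},
\end{equation*}
with $\osc(s)=0$ if $V_s=\{0\}$. We call the surface \emph{$\beta$-separated} if $\osc(s)\to0$ as $s\to\infty$. This property is preserved when $\beta$ increases. It implies the same statement with $\partial_y$ in place of $\partial_x$, because $\norm{\nabla v}^2=s^2+O(s^{-\beta})$ for unit vectors $v\in V_s$.

\begin{Proposition}\label{prop:stretch}
For $\beta>6$, the set $Z(\beta)$ of all $\tau$ for which $X_\tau$ is not $\beta$-separated has Hausdorff dimension at most $6/\beta$.
\end{Proposition}

\begin{proof}
Identify $X_\tau$ with $X$ and put $\rho=\tau^{-2}$. The Laplacian of $X_\tau$ then belongs to the form
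\begin{equation*}
q_\rho(v)=\rho B(v)+\norm{\partial_yv}^2,\qquad B(v)=\norm{\partial_xv}^2,
\end{equation*}
on $H^1(X)$. Fix a compact interval $I\subset(0,\infty)$ and $\gamma>0$. For $S\in\{2,4,8,\dots\}$ let $I_S$ be the set of $\rho\in I$ with the following property: for some $s\in[S,2S]$ the space $V_s$ of $q_\rho$ contains unit vectors $v_\pm$ with $B(v_+)-B(v_-)\geq\gamma$. Taking countable unions over $I$ and $\gamma$, it suffices to bound the dimension of $\limsup_SI_S$.

Let $\Lambda_k(\rho)=\lambda_1(\rho)+\dots+\lambda_k(\rho)$. By Ky Fan's principle, $\Lambda_k(\rho)$ is the minimum of $\sum_{j\leq k}q_\rho(v_j)$ over all orthonormal families $v_1,\dots,v_k$. Thus $\Lambda_k$ is concave. Moreover $0\leq\Lambda_k\leq Ck^2$ locally uniformly in $\rho$. Therefore $\mu_k=-\Lambda_k''$ is a positive measure, with mass at most $Ck^2$ on a fixed neighbourhood of $I$. Choose $C_0$ such that for $\rho\in I$ at most $C_0S^2$ eigenvalues lie below $5S^2$. Then $\mu=\sum_{k\leq C_0S^2}\mu_k$ has mass at most $CS^6$ on that neighbourhood.

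Let $\rho\in I_S$, with $s$ and $v_\pm$ as above, and let $k-1$ be the number of eigenvalues below $s^2-s^{-\beta}$. Then $k\leq C_0S^2$. The vectors $v_\pm$ are orthogonal to the first $k-1$ eigenfunctions, and $q_\rho(v_\pm)\leq\lambda_k(\rho)+2S^{-\beta}$. Put $\delta=8S^{-\beta}/\gamma$. We test $\Lambda_k(\rho\pm\delta)$ with these $k-1$ eigenfunctions together with $v_\mp$, and add the two inequalities. This gives
\begin{equation*}
\Lambda_k(\rho+\delta)+\Lambda_k(\rho-\delta)-2\Lambda_k(\rho)\leq4S^{-\beta}-\delta\gamma=-\delta\gamma/2 .
\end{equation*}
The left-hand side equals $-\int(\delta-\abs{\rho'-\rho})_+\,d\mu_k(\rho')$. Hence $\mu((\rho-\delta,\rho+\delta))\geq\gamma/2$.

A subset of $I_S$ with mutual distances at least $2\delta$ thus has at most $CS^6$ elements. So $I_S$ is covered by $CS^6$ intervals of length $CS^{-\beta}$. Since $\sum_SS^{6-\beta d}<\infty$ for $d>6/\beta$, the claim follows.
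\end{proof}

We define
\begin{equation*}
Z_0=\bigcap_{\beta>6}Z(\beta),\qquad Z_1=\bigcup_{l\geq1}Z(6+1/l).
\end{equation*}
Then $Z_0$ has dimension zero and $Z_1$ has measure zero. From now on we drop the index $\tau$. It remains to prove \eqref{eq:main} on a $\beta$-separated surface $X$, for some $M$ if $\omega$ is measurable, and for every $M>\beta+1$ if $\omega$ is open.

\subsection{Almost every ray meets $\omega$}
We need two classical theorems on translation surfaces.
\begin{enumerate}
\item[(i)] For almost every direction the linear flow is uniquely ergodic, so that every infinite half-trajectory in this direction is equidistributed \cite{KMS}.
\item[(ii)] Allow finitely many marked points in addition to the cone points. The number of geodesic segments of length at most $T$ which join two such points and contain none in their interior is at most $CT^2$ \cite{Masur}. The constant is uniform on compact families of marked surfaces \cite{EM,Vorobets}.
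\end{enumerate}

\begin{Lemma}\label{lem:rays}
Let $p\in\Sigma$. If $K\subset X\setminus\Sigma$ is compact and $g\geq0$ vanishes outside $K$, then
\begin{equation}\label{eq:rays}
\int\!\!\int_0^Tg(\gamma_\theta(r))\,dr\,d\theta\leq C_KT\int_Xg\qquad\text{for all }T>0.
\end{equation}
If $\omega$ has positive measure, then almost every ray from $p$ meets $\omega$ in a set of positive length.
\end{Lemma}

\begin{proof}
The map $(r,\theta)\mapsto\gamma_\theta(r)$ is a local diffeomorphism with Jacobian $r$. So the left-hand side of \eqref{eq:rays} equals $\int g(z)\sum\ell^{-1}\,dz$, where the sum runs over the lengths $\ell\leq T$ of the rays from $p$ to $z$. A ray is not periodic, so it passes through $z$ at most once. Marking $z$ and using (ii), we see that the sum is at most $C_KT$ for $z\in K$.

For the second claim we may assume that $\omega$ is compact and lies in the interior of $K$. Let $\Theta_0$ be the set of directions whose rays meet $\omega$ in length zero. Let $\chi:X\to[0,1]$ be continuous, supported in $K$ and equal to $1$ on $\omega$. By (i), dominated convergence and \eqref{eq:rays},
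\begin{equation*}
\abs{\Theta_0}\frac{\abs{\omega}}{\abs{X}}\leq\lim_{T\to\infty}\int_{\Theta_0}\frac1T\int_0^T\chi(\gamma_\theta(r))\,dr\,d\theta\leq C_K\int_{X\setminus\omega}\chi .
\end{equation*}
The right-hand side can be made arbitrarily small, so $\abs{\Theta_0}=0$.
\end{proof}

\subsection{Eigenfunctions at complex radii}

\begin{Lemma}\label{lem:extension}
Suppose that the ball of radius $R$ around $p$ is conical with angle $2\pi N$, $N\geq1$. Let $\phi$ be an eigenfunction with eigenvalue $\sigma^2\geq1$. Then $\abs{c_\nu(\phi)}\leq C\sigma\norm{\phi}$ for $\abs{\nu}\leq\sigma R$, and
\begin{equation*}
\sum_\nu\abs{c_\nu(\phi)J_{\abs{\nu}}(\sigma\zeta)}\leq C\sigma^2e^{\sigma\abs{\Im\zeta}}\norm{\phi}\qquad\text{for }\abs{\zeta}\leq R/2,\ \abs{\arg\zeta}\leq\pi .
\end{equation*}
The series converges uniformly, and $C$ depends only on $N$ and $R$.
\end{Lemma}

\begin{proof}
Let $\norm{\phi}=1$ and $m=\abs{\nu}$. Then $\abs{c_\nu}^2\int_0^RJ_m(\sigma r)^2r\,dr\leq1$. Since $J_0\geq1/2$ on $[0,1]$, this gives $\abs{c_0}\leq C\sigma$. For $m>0$ put $x_0=\min(1,\sigma R/m)$. By \eqref{eq:B2},
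\begin{equation*}
\int_0^RJ_m(\sigma r)^2r\,dr\geq c\,\frac{m^{4/3}}{\sigma^2}\int_0^{x_0}x^{2m+1}dx\geq c\,\sigma^{-2}x_0^{2m+2}.
\end{equation*}
Thus $\abs{c_\nu}\leq C\sigma x_0^{-m-1}$. For the $O(\sigma)$ terms with $m\leq\sigma R$ we use the first bound in \eqref{eq:B1}. For $m>\sigma R$ the second bound and $\Gamma(m+1)\geq(m/e)^m$ give $\abs{c_\nu J_m(\sigma\zeta)}\leq Cm(e/4)^me^{\sigma\abs{\Im\zeta}}$, which is summable.
\end{proof}

\subsection{The singular coefficients are observed}
Let $\B_s$ be the span of the eigenfunctions whose eigenvalues $\sigma^2$ satisfy $\abs{\sigma-s}\leq1$. Every $u\in\B_s$ is a sum of $O(s^2)$ orthogonal eigenfunctions $u^k$ with eigenvalues $\sigma_k^2$. At a cone point we put
\begin{equation*}
b_\nu(u)=\sum_kc_\nu(u^k)(\sigma_k/s)^{\abs{\nu}},
\end{equation*}
so that
\begin{equation}\label{eq:leading}
u_\nu(r)=b_\nu(u)J_{\abs{\nu}}(sr)+O(r^{\abs{\nu}+2})\qquad\text{as }r\to0 .
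\end{equation}
The error term may be differentiated. Let $b(u)$ be the maximum of $\abs{b_\nu(u)}$ over all cone points and all $0<\abs{\nu}<1$, with $b(u)=0$ if $\Sigma$ is empty. These are the coefficients which prevent $u$ from having square integrable second derivatives.

\begin{Proposition}\label{prop:singular}
Let $\omega$ have positive measure. Let $u\in\B_s$ and $f=(-\Delta-s^2)u$ satisfy
\begin{equation*}
\norm{u}\leq1,\qquad\norm{u}_\omega+s^{-1}\norm{f}\leq\eps,\qquad\text{where }0<\eps\leq1 .
\end{equation*}
\begin{enumerate}
\item[(a)] There is $\vartheta\in(0,1)$, depending only on $X$ and $\omega$, such that $b(u)\lesssim s^5\eps^\vartheta$.
\item[(b)] If $\omega$ is open, then $b(u)\lesssim s^{1/2+\kappa}(\eps+s^{-n})^{1-\kappa}$ for all $\kappa\in(0,1/4)$ and $n\geq1$.
\end{enumerate}
\end{Proposition}

We fix a cone point $p$. Replacing $u$ by $\overline u$ exchanges $\nu$ and $-\nu$, so it suffices to consider $0<\nu<1$. Both parts rest on the identity
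\begin{equation}\label{eq:identity}
e^{\frac{i\pi\abs{\nu}}2}e^{i\nu(\theta+\frac\pi2)}-e^{-\frac{i\pi\abs{\nu}}2}e^{i\nu(\theta-\frac\pi2)}=
\begin{cases}2i\sin(\pi\nu)e^{i\nu\theta}&\text{if }\nu>0,\\0&\text{if }\nu\leq0.\end{cases}
\end{equation}
It shows that the difference between an incoming wave and the outgoing wave on an opposite ray is holomorphic in the angle.

\subsubsection{Proof of (a)}
We may assume that $\omega$ is compact and disjoint from $\Sigma$. By Lemma \ref{lem:rays} there are $T\geq r_0$, $d>0$ and a set $\Theta$ of directions of relative measure at least $7/8$ such that for $\theta\in\Theta$:
\begin{itemize}
\item $\gamma_\theta(r)$ has distance at least $d$ from $\Sigma$ for $r_0/4\leq r\leq T+1$;
\item the set of $r\in[0,T]$ with $\gamma_\theta(r)\in\omega$ has length at least $d$.
\end{itemize}
Put $\varphi_\theta(r)=u(\gamma_\theta(r))$. We apply \eqref{eq:rays} to $g=1_\omega\abs{u}^2$ and use Chebyshev's inequality, first in $\theta$ and then in $r$. This yields a set $\Theta_u\subset\Theta$ of relative measure at least $3/4$ such that for $\theta\in\Theta_u$
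\begin{equation}\label{eq:smallset}
\abs{\varphi_\theta}\leq C\eps\quad\text{on a subset of $[0,T]$ of length at least }d/2 .
\end{equation}

Now we continue $\varphi_\theta$ to complex $r$. We apply Lemma \ref{lem:extension} to each $u^k$, once at $p$ with $R=r_0$, and once at each regular point $\gamma_\theta(r)$, $r_0/4\leq r\leq T+1$, with a small fixed $R$. The local extensions agree on the positive real axis. So for a small $\eta>0$, independent of $\theta\in\Theta$ and $s$, the function $\varphi_\theta$ extends holomorphically to each of the rectangles
\begin{equation*}
\mathcal D_\pm=\{\zeta;\ -\eta<\Re\zeta<T+\eta,\ 0<\pm\Im\zeta<2\eta\}.
\end{equation*}
The extensions are continuous up to $[0,T]$ and satisfy $\abs{\varphi_\theta(\zeta)e^{\pm is\zeta}}\leq Cs^4$ on $\mathcal D_\pm$. The Poisson kernel of $\mathcal D_\pm$ with pole $\pm i\eta$ is bounded below on $[0,T]$. By \eqref{eq:smallset} and the two-constants theorem there is a fixed $\vartheta_1\in(0,1)$ with
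\begin{equation}\label{eq:complexsmall}
e^{-s\eta}\abs{\varphi_\theta(\pm i\eta)}\leq Cs^4\eps^{\vartheta_1}\qquad\text{for }\theta\in\Theta_u .
\end{equation}

The series \eqref{eq:expansion} defines $\varphi_\theta(\pm i\eta)$ for \emph{all} $\theta$. We have $J_m(\pm iw)=e^{\pm i\pi m/2}I_m(w)$, where $I_m$ is the modified Bessel function. Hence \eqref{eq:identity} gives
\begin{align*}
F(\theta)&:=e^{-s\eta}\big(\varphi_{\theta+\pi/2}(i\eta)-\varphi_{\theta-\pi/2}(-i\eta)\big)\\
&\phantom{:}=\sum_{\nu>0}2i\sin(\pi\nu)\,e^{-s\eta}\sum_kc_\nu(u^k)I_\nu(\sigma_k\eta)\,e^{i\nu\theta}.
\end{align*}
By Lemma \ref{lem:extension} this series converges absolutely and $\abs{F}\leq Cs^4$. By \eqref{eq:complexsmall}, $\abs{F}\leq Cs^4\eps^{\vartheta_1}$ on a set of relative measure at least $1/2$. We apply \eqref{eq:twoconst} and use $I_\nu(s\eta)\geq cs^{-1/2}e^{s\eta}$. With $\vartheta=\vartheta_1/6$ we get
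\begin{equation*}
\Big|\sum_kc_\nu(u^k)\frac{I_\nu(\sigma_k\eta)}{I_\nu(s\eta)}\Big|\lesssim s^5\eps^\vartheta\qquad\text{for }0<\nu<1 .
\end{equation*}
Both $I_\nu(\sigma_k\eta)/I_\nu(s\eta)$ and $(\sigma_k/s)^\nu$ equal $1+O(\abs{\sigma_k-s})$. So the sum differs from $b_\nu(u)$ by at most
\begin{equation*}
Cs\sum_k\abs{\sigma_k-s}\norm{u^k}\lesssim s^2\Big(\sum_k\abs{\sigma_k-s}^2\norm{u^k}^2\Big)^{1/2}\leq s\norm{f}\leq s^2\eps .
\end{equation*}
This proves (a). \qed

\subsubsection{Proof of (b)}
Here we move along the rays by semiclassical propagation with $h=1/s$, which costs no power of $\eps$. We use it in the following form; see \cite[Appendix E.4]{DZ}. Let $\mathcal K$ be a compact set of unit covectors over $X\setminus\Sigma$. Assume that the geodesic through each of them reaches $\omega$ inside $X\setminus\Sigma$, forwards or backwards in time. Then there is a compactly supported semiclassical pseudodifferential operator $Q$ on $X\setminus\Sigma$, microlocally equal to the identity near $\mathcal K$, such that for every $n$
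\begin{equation}\label{eq:propagation}
\norm{Qu}\lesssim\norm{u}_\omega+s^{-1}\norm{f}+s^{-n}\norm{u}.
\end{equation}

\emph{Step 1: incoming and outgoing coefficients.} Choose $\chi_0\in C_c^\infty((r_0/2,r_0))$ with integral $1$. For $\abs{\nu}\leq2s^\kappa$ put
\begin{equation*}
W^\pm_\nu(r)=r\big(u_\nu\,\partial_r[H^\pm_{\abs{\nu}}(sr)]-H^\pm_{\abs{\nu}}(sr)\,\partial_ru_\nu\big),\qquad c^\pm_\nu=\pm\frac{\pi}{2i}\int\chi_0W^\pm_\nu\,dr .
\end{equation*}
Bessel's equation gives $\partial_rW_\nu^\pm=rH^\pm_{\abs{\nu}}(sr)f_\nu$. By \eqref{eq:leading} and the Wronskian relation between $J_m$ and $H_m^\pm$ we have $W^\pm_\nu(0+)=\pm\frac{2i}\pi b_\nu(u)$. In particular
\begin{equation*}
W_\nu^+(r)+W_\nu^-(r)=2\int_0^rJ_{\abs{\nu}}(sr')f_\nu(r')\,r'dr'.
\end{equation*}
Lommel's formula $2\int_0^RJ_m(w)^2w\,dw=R^2J_m'(R)^2+(R^2-m^2)J_m(R)^2$ and \eqref{eq:B3} show that $\int_0^{r_0}J_{\abs{\nu}}(sr)^2r\,dr\lesssim s^{-1}$, uniformly for $\abs{\nu}\leq2s^\kappa$. For $0<\nu<1$ the same bound holds for $\abs{H^+_\nu}^2$, because $H^+_\nu(w)=O(w^{-\nu})$ near $0$. By the Cauchy--Schwarz inequality,
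\begin{equation}\label{eq:compare}
\abs{c^+_\nu-c^-_\nu}\lesssim s^{1/2}\eps\quad(\abs{\nu}\leq2s^\kappa),\qquad\abs{c^+_\nu-b_\nu(u)}\lesssim s^{1/2}\eps\quad(0<\nu<1).
\end{equation}

\emph{Step 2: the amplitudes are small in most directions.} Let $\chi_1\in C_c^\infty((-2,2))$ equal $1$ on $[-1,1]$ and put
\begin{equation*}
F^\pm(\theta)=\sum_\nu\chi_1(\nu s^{-\kappa})\,e^{\pm\frac{i\pi\abs{\nu}}2}c^\pm_\nu e^{i\nu\theta}.
\end{equation*}
In the definition of $c_\nu^\pm$ we integrate by parts to remove the derivative from $u_\nu$, and then insert \eqref{eq:B3} with $L$ large. The factors $e^{\pm i\pi\abs{\nu}/2}$ cancel, and we obtain
\begin{equation*}
F^\pm(\theta)=s^{1/2}\int_Xu\,\Psi^\pm_\theta+O(s^{-n}),
\end{equation*}
where
\begin{equation*}
\Psi_\theta^\pm(r,\theta')=e^{\pm isr}\sum_{l<L}g^\pm_l(r)\sum_\nu\chi_1(\nu s^{-\kappa})\Big(\frac{\nu^2}s\Big)^le^{i\nu(\theta-\theta')}.
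\end{equation*}
The functions $g_l^\pm$ are supported in the support of $\chi_0$, and all their derivatives are bounded uniformly in $s$. The amplitude $e^{\mp isr}\Psi_\theta^\pm$ is $O(s^\kappa)$, and each derivative costs at most a factor $s^\kappa$. By Poisson summation it is $O(s^{-\infty})$, with all derivatives, outside any fixed neighbourhood of $\theta'=\theta$. So the semiclassical wavefront set of $\Psi_\theta^\pm$ consists of unit covectors tangent to $\gamma_\theta$, uniformly in $\theta$.

By Lemma \ref{lem:rays}, the directions whose rays reach $\omega\setminus\Sigma$ form an open set of full measure. Choose a compact subset $\Theta$ of relative measure at least $1-\kappa/6$. Let $\mathcal K$ consist of the unit covectors, of both orientations, tangent to $\gamma_\theta$ at $\gamma_\theta(r)$ with $\theta\in\Theta$ and $r_0/2\leq r\leq r_0$. For $\theta\in\Theta$ we may replace $u$ by $Qu$ in $\int u\Psi^\pm_\theta$, up to an error $O(s^{-\infty})$. Thus \eqref{eq:propagation} gives
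\begin{equation}\label{eq:amplitudes}
\abs{F^\pm}\lesssim s^{1/2+\kappa}\ \text{ everywhere},\qquad\abs{F^\pm}\lesssim s^{1/2+\kappa}(\eps+s^{-n})\ \text{ on }\Theta .
\end{equation}

\emph{Step 3: analytic continuation.} By \eqref{eq:identity} and \eqref{eq:compare},
\begin{equation*}
\sum_{\nu>0}2i\sin(\pi\nu)\chi_1(\nu s^{-\kappa})c^+_\nu e^{i\nu\theta}=F^+(\theta+\tfrac\pi2)-F^-(\theta-\tfrac\pi2)+O(s^{1/2+\kappa}\eps).
\end{equation*}
Both $\theta+\pi/2$ and $\theta-\pi/2$ lie in $\Theta$, except for $\theta$ in a set of relative measure at most $\kappa/3$. So \eqref{eq:amplitudes} and \eqref{eq:twoconst} give $\abs{c_\nu^+}\lesssim s^{1/2+\kappa}(\eps+s^{-n})^{1-\kappa}$ for $0<\nu<1$. By \eqref{eq:compare} the same bound holds for $b_\nu(u)$. \qed

\subsection{Differentiating a quasimode}
Let $\Pi$ be the orthogonal projection onto $V_s$. The spectral theorem gives
\begin{equation}\label{eq:spectral}
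\norm{(1-\Pi)w}\leq s^\beta\norm{(\Delta+s^2)w}\qquad\text{for }w\in D(\Delta).
\end{equation}

\begin{Lemma}\label{lem:derivative}
Let $u\in\B_s$ and $f=(-\Delta-s^2)u$. Then for $j=1,2$
\begin{equation*}
\norm{(1-\Pi)\partial_ju}\lesssim s^{\beta+1}\big(\norm{f}+s^{1/2}b(u)\big).
\end{equation*}
\end{Lemma}

\begin{proof}
Let $\chi$ be smooth, equal to $1$ for $r\leq r_0/2$ and to $0$ for $r\geq r_0$. Define
\begin{equation*}
u^\sharp=\sum_{p\in\Sigma}\ \sum_{0<\abs{\nu}<1}b_\nu(u)\chi(r)J_{\abs{\nu}}(sr)e^{i\nu\theta},\qquad\tilde u=u-u^\sharp .
\end{equation*}
Consider the expansion of $\tilde u$ at a cone point. The terms with $\nu=0,\pm1$ are smooth functions of $r\cos\theta$ and $r\sin\theta$. Those with $0<\abs{\nu}<1$ are $O(r^{2+\abs{\nu}})$ by \eqref{eq:leading}. The remaining ones are $O(r^{1+1/N})$. By the bounds in the proof of Lemma \ref{lem:extension}, the series may be differentiated term by term near $r=0$. So the second derivatives of $\tilde u$ are $O(r^{-1+1/N})$, and hence $\partial_j\tilde u\in H^1(X)$.

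The function $(\Delta+s^2)u^\sharp$ is smooth and supported in the annuli $r_0/2\leq r\leq r_0$. The asymptotics of the Bessel functions give
\begin{equation*}
\norm{\nabla u^\sharp}\lesssim s^{1/2}b(u),\qquad\norm{\nabla(\Delta+s^2)u^\sharp}\lesssim s^{3/2}b(u).
\end{equation*}
Also $f\in\B_s$, so $\norm{\nabla f}\leq(s+1)\norm{f}$. On $X\setminus\Sigma$ we have
\begin{equation*}
(\Delta+s^2)\partial_j\tilde u=-\partial_jf-\partial_j(\Delta+s^2)u^\sharp .
\end{equation*}
The right-hand side is in $L^2$, with norm $\lesssim s\norm{f}+s^{3/2}b(u)$. Thus $\partial_j\tilde u\in D(\Delta)$. Now apply \eqref{eq:spectral} to $\partial_j\tilde u$ and add the bound for $\partial_ju^\sharp$.
\end{proof}

\subsection{Propagation along horizontal and vertical lines}

\begin{Lemma}\label{lem:ode}
Let $\omega$ have positive measure. There is $C$ such that for all $\xi_1,\xi_2\geq0$ and all $v,w_1,w_2\in H^1(X)$
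\begin{equation*}
\norm{v}\leq C\norm{v}_\omega+C\sum_{j=1}^2\Big(\norm{\partial_jv-w_j}+\frac{\norm{\partial_jw_j+\xi_j^2v}}{1+\xi_j}\Big).
\end{equation*}
\end{Lemma}

\begin{proof}
We begin on a bounded interval $I$. Let $\xi\geq0$ and let $v_0$ be a real solution of $v_0''+\xi^2v_0=0$ with $\sup_I\abs{v_0}=1$. The set $\{x\in I;\,\abs{v_0(x)}\leq\delta\}$ has length at most $C\delta$, uniformly in $\xi$. For $\xi\geq1$ this is clear, since $v_0$ is a sine wave of amplitude at least $1$. For $\xi\leq1$ we have $\abs{v_0}+\abs{v_0'}\geq c$ on $I$, and $v_0$ has a bounded number of intervals of monotonicity. Taking real and imaginary parts, we conclude that every complex solution satisfies $\norm{v_0}_{L^2(I)}\leq C_d\norm{v_0}_{L^2(G)}$ for all $G\subset I$ with $\abs{G}\geq d$.

If $v'=w+e_1$ and $w'=-\xi^2v+e_2$ on $I$, then
\begin{equation*}
v(x)=v_0(x)+\int_{\inf I}^x\Big(\cos(\xi(x-x'))e_1(x')+\frac{\sin(\xi(x-x'))}{\xi}e_2(x')\Big)dx'
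\end{equation*}
for some solution $v_0$. Therefore
\begin{equation}\label{eq:1d}
\norm{v}_{L^2(I)}\leq C_d\big(\norm{v}_{L^2(G)}+\norm{e_1}_{L^2(I)}+(1+\xi)^{-1}\norm{e_2}_{L^2(I)}\big).
\end{equation}

Next let $I_1\times I_2\subset X\setminus\Sigma$ be an open rectangle with sides parallel to the axes, and let $\omega'$ be a subset of positive measure. There are $d>0$ and a set $G\subset I_2$ of positive length such that the horizontal slices of $\omega'$ over $G$ have length at least $d$. We apply \eqref{eq:1d} on these horizontal lines to control $v$ on $I_1\times G$. Then we apply it on all vertical lines. This bounds $\norm{v}_{I_1\times I_2}$ by $C\norm{v}_{\omega'}$ plus the error terms of the lemma.

Finally, $X$ is covered up to a null set by finitely many such rectangles with connected union. Indeed, at a cone point of angle $2\pi N$ we take the $4N$ small squares having a corner there, and the rest of $X$ is covered by compactness. One of the rectangles meets $\omega$ in positive measure. Passing from rectangle to overlapping rectangle proves the lemma.
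\end{proof}

\subsection{Conclusion}
Let $X$ be $\beta$-separated. If $\omega$ is open, let $M>\beta+1$ be arbitrary. Otherwise let $M=(\beta+7)/\vartheta$, with $\vartheta$ from Proposition \ref{prop:singular}(a).

Suppose that \eqref{eq:main} fails along a sequence $s\to\infty$. Then there are functions $u$ with $\norm{u}=1$ such that, with $f=(-\Delta-s^2)u$,
\begin{equation*}
\norm{f}+s\norm{u}_\omega\lesssim s^{-M}.
\end{equation*}
The projection of $u$ onto $\B_s$ differs from $u$ by at most $\norm{f}/s$. After projecting and normalizing we may therefore assume that $u\in\B_s$.

We apply Proposition \ref{prop:singular} with $\eps=Cs^{-M-1}$. If $\omega$ is open, part (b) with $n\geq M+1$ gives $s^{1/2}b(u)\lesssim s^{-M+\kappa(M+2)}$, and we choose $\kappa$ small. Otherwise we use part (a). In both cases
\begin{equation*}
s^{\beta+1}\big(\norm{f}+s^{1/2}b(u)\big)\to0 .
\end{equation*}
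So $\norm{(1-\Pi)\partial_ju}\to0$ by Lemma \ref{lem:derivative}. Since $u-\Pi u\in\B_s$, we also get from \eqref{eq:spectral} that $\norm{u-\Pi u}_{H^1}\lesssim s^{\beta+1}\norm{f}\to0$. Put
\begin{equation*}
v=\frac{\Pi u}{\norm{\Pi u}},\qquad w_j=\Pi\partial_jv,\qquad e_j=\partial_jv-w_j,\qquad\xi_j=\norm{\partial_jv}.
\end{equation*}
Then $\norm{v}=1$, $\norm{v}_\omega\to0$ and $\norm{e_j}\to0$. By orthogonality and the skew-symmetry of $\partial_j$,
\begin{equation*}
\norm{w_j}^2=\xi_j^2-\norm{e_j}^2,\qquad\langle\partial_jw_j,v\rangle=-\norm{w_j}^2 .
\end{equation*}
Both $v$ and $w_j$ lie in $V_s$. As $X$ is $\beta$-separated, we have $\norm{\partial_jw_j}^2\leq(\xi_j^2+o(1))\norm{w_j}^2$. It follows that
\begin{align*}
\norm{\partial_jw_j+\xi_j^2v}^2&\leq(\xi_j^2+o(1))\norm{w_j}^2-2\xi_j^2\norm{w_j}^2+\xi_j^4\\
&\leq\xi_j^2\big(\norm{e_j}^2+o(1)\big).
\end{align*}
Hence every term on the right-hand side of Lemma \ref{lem:ode} tends to zero, while $\norm{v}=1$. This contradiction proves \eqref{eq:main}.

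For $\tau\notin Z_0$ the surface $X_\tau$ is $\beta$-separated for some $\beta$, and for $\tau\notin Z_1$ it is $\beta$-separated for every $\beta>6$. Theorem \ref{thm:main} follows. \qed

\section{Decay rate for the damped wave equation}\label{sec:decay}

It remains to prove Theorem \ref{thm:goal} and Remark \ref{rem:variants}. Take the four images of $\Omega$ under the group generated by the reflections $x\mapsto-x$ and $y\mapsto-y$. Glue each vertical side of a copy to the corresponding side of its image under the first reflection, and each horizontal side to the corresponding side of its image under the second. The result is a translation surface $X$, in which the reflex vertices of $\Omega$ become cone points of angle $6\pi$. The same construction applied to $\Omega_\tau$ gives $X_\tau$. Let $Z_0$ and $Z_1$ be the sets given by Theorem \ref{thm:main} for $X$.

A function in the domain of the Dirichlet Laplacian on $\Omega_\tau$ extends to a function on $X_\tau$ which is odd under both reflections. For the Neumann Laplacian we take the even extension. Splitting test functions into their four parity components, one sees that the extension lies in $D(\Delta)$ and that extending commutes with $\Delta$. So \eqref{eq:main} holds on $\Omega_\tau$, up to a constant factor, for both boundary conditions.

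Let $a$ be a damping on $\Omega_\tau$ or on $X_\tau$. Choose a set $\omega$ of positive measure on which $a$ is bounded below by a positive constant. In case (b) choose it open. Let $P(s)u=g$. The imaginary part of $\langle P(s)u,u\rangle$ gives
\begin{equation*}
2s\norm{a^{1/2}u}^2\leq\norm{g}\norm{u}.
\end{equation*}
Since $(-\Delta-s^2)u=g-2isau$ and $a$ is bounded, we obtain
\begin{equation*}
\norm{(\Delta+s^2)u}+s\norm{u}_\omega\lesssim\norm{g}+s\norm{a^{1/2}u}\lesssim\norm{g}+s^{1/2}\norm{g}^{1/2}\norm{u}^{1/2}.
\end{equation*}
We insert this in \eqref{eq:main} and absorb the factor $\norm{u}^{1/2}$. The result is
\begin{equation*}
\norm{u}\lesssim s^{2M+1}\norm{P(s)u}.
\end{equation*}

Eigenfunctions are real analytic on the connected set $\Omega_\tau$, respectively $X_\tau\setminus\Sigma$, so they vanish only on null sets. Thus Proposition \ref{prop:AL} applies and gives
\begin{equation*}
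\E(t)\lesssim t^{-\frac1{2M+2}} .
\end{equation*}
This is part (a) of Theorem \ref{thm:goal}. In the situation of part (b) every $M>7$ is allowed, which gives every exponent $\alpha<1/16$. \qed

\end{document}
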